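\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}
\newtheorem*{question}{Question}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{Backward dynamics of proper holomorphic maps\\ and the injectivity problem on twisted domains.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}
The disc has proper holomorphic self-maps of every degree. By a theorem of Alexander (\cite{Al}, 1977), the ball of $\C^n$, $n\geq2$, has none besides its automorphisms. Pinchuk \cite{Pi1,Pi2} obtained the same rigidity for strictly pseudoconvex domains. The following problem dates from that period.

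\begin{question}
Let $\om\subset\C^n$, $n\geq2$, be a smoothly bounded pseudoconvex domain. Is every proper holomorphic map $\om\to\om$ injective?
\end{question}

Two kinds of hypotheses have led to positive answers. The first restricts the weakly pseudoconvex locus. Bedford and Bell (\cite{BB}, 1982) treated real analytic boundaries, and Diederich and Forn\ae ss (\cite{DF3}, 1982) the case where this locus is small. The second is symmetry. Berteloot (\cite{Be}, 1998) dealt with complete Reinhardt domains, and Coupet, Pan and Sukhov (\cite{CPS}, 2001) with quasi-circular domains of finite type in $\C^2$. Opshtein (\cite{Op1}, 2005) brought dynamics into the problem. In $\C^2$ he settled the case of recurrent maps on domains with a plurisubharmonic (psh) defining function, and that of a class of complete circular domains. He later treated maps with an orbit accumulating at a strictly pseudoconvex point \cite{Op2}, and Janardhanan \cite{Ja} used his work for balanced domains of finite type in $\C^n$. We refer to \cite{PSS} for a survey and to \cite{Ed} for recent progress on real analytic boundaries.

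In most of these works one first extends the map smoothly to the whole boundary, for instance through the regularity of the Bergman projection \cite{BC}, and then follows the branch locus there. This route is closed on domains whose normal winds along analytic sets in the boundary, such as the worm domains \cite{DF2,Ba,Ch}.

\medskip
Here we follow backward orbits inside the domain, and we never extend the map to a weakly pseudoconvex point. We push the normal vector field forward by the iterates. After normalization these direct images accumulate on holomorphic vector fields, which may be multivalued, and whose flows preserve the fibres of the iterates. Such a flow moves most of a fibre away from the boundary, to a region where there is not enough room for it.

The domains that we can treat are those with the following property.
\begin{quote}
{\bf (H)} There is a smooth closed real $1$-form $\beta$ near $\overline\om$ such that, for every $\eta\in(0,1)$, some smooth defining function $\rho_\eta$ of $\om$ makes $-(-e^{B}\rho_\eta)^\eta$ psh in $\om$ for all local primitives $B$ of $\beta$.
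\end{quote}
For $\beta=0$ this says that the Diederich--Forn\ae ss index of $\om$ equals one. The form $\beta$ absorbs the winding of the normal, and (H) holds on domains of arbitrarily small index.

\begin{theorem}\label{main}
Let $\om\subset\C^n$, $n\geq 2$, be a smoothly bounded pseudoconvex domain satisfying {\rm(H)}. Every proper holomorphic map $f:\om\to\om$ is an automorphism.
\end{theorem}

Nothing is assumed on the boundary behaviour or on the dynamics of $f$.

\begin{corollary}
In every dimension $n\geq2$, the answer to the Question is positive for the worm domains, and for all domains with a multivalued psh defining function whose branches differ by constant factors. It is also positive for domains of finite type, for $B$-regular domains and for convex domains.
\end{corollary}

We do not settle the Question in full. Condition (H) asks that the winding of the normal come from a cohomology class of the whole domain, and we do not expect this of every pseudoconvex domain.

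The construction of the vector field does not require the maps to be iterates. It therefore gives a compactness theorem in which no bound on the degrees is assumed.

\begin{theorem}\label{compact}
Let $\om,\om'\subset\C^n$, $n\geq2$, be smoothly bounded and pseudoconvex. Suppose that $\om$ has Diederich--Forn\ae ss index one and that $\operatorname{Aut}\om'$ is discrete. Then the proper holomorphic maps $\om\to\om'$ have bounded degrees, and they form a compact set for locally uniform convergence.
\end{theorem}

Several ingredients have antecedents. Bedford and Pinchuk \cite{BP} obtained a holomorphic vector field from a noncompact sequence of automorphisms by scaling. Our normalized sums over fibres are modelled on Patterson's construction \cite{Pa}. The action of a proper map on the finite dimensional algebra of tangent holomorphic fields was exploited, in the presence of symmetry, in \cite{Be} and \cite{CPS}. Almost holomorphic normal fields, and the cohomology class that obstructs them, come from Boas and Straube \cite{BS}.

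\medskip
The first part fixes the formalism of multivalued objects and gives the examples behind the Corollary. The second collects preliminary facts. The third runs the argument on circular domains, where the vector field is given in advance. In the fourth we bound the number of points that a fibre of an iterate can have away from the boundary. The vector field is constructed in the fifth part, and the sixth contains the proofs of the two theorems. A regularity statement for vector fields is left to an appendix.

\paragraph{Notations:}
\begin{itemize}
\item Domains are bounded and pseudoconvex, with $\mathcal C^\infty$ boundary $b\om$. The nonempty set of strictly pseudoconvex boundary points is $S$.
\item $\delta$ is a fixed function such that $-\delta$ is a smooth defining function of $\om$ and $-\delta^a$ is psh for some $a\in(0,1)$. It exists by \cite{DF1}. On a second domain $\om'$ we write $\delta'$, with the same $a$.
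\item $\B$ is a fixed closed ball whose double $2\B$ lies in the target domain.
\item $H\phi(v,w)=\sum\phi_{j\bar l}\,v_j\overline{w_l}$ and $H\phi(v)=H\phi(v,v)$.
\item Vector fields are of type $(1,0)$. The flow of $X$ is that of $\dot z=X(z)$, so that $\dot\delta=2\re X\delta$.
\item $J_F=\det F'$, and $J_m=J_{f^m}$ for the iterates of $f$.
\end{itemize}

\section{Twisted domains.}
We call \emph{twist} a smooth closed real $1$-form $\beta$ near $\overline\om$. A function or vector field $q$ \emph{of weight $j$} is a family $(q_B)$ indexed by the local primitives $B$ of $\beta$, with $q_{B+c}=e^{jc}q_B$ for constants $c$. It is holomorphic, psh or positive if the $q_B$ are. Its \emph{size} is the ordinary function $\|q\|=e^{-jB}|q_B|$. Inequalities between objects of equal weight make sense, and we usually drop the index $B$.

Let $F:\om\to\om'$ be a proper holomorphic map between domains with twists $\beta,\beta'$. It is a finite branched covering. A \emph{lift} of $F$ is a real function $\sigma$ on $\om$ such that $F^*\beta'=\beta+d\sigma$. It attaches to a primitive $B'$ of $\beta'$ the primitive $B=B'\circ F-\sigma$ of $\beta$. With this convention we define
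\[
F_*q(z)=\sum_{F(x)=z}q(x),\qquad F_*X(z)=\sum_{F(x)=z}F'(x)X(x),\qquad F^*X'=(F')^{-1}\,X'\circ F,
\]
points being counted with multiplicity. These operations preserve weights, and $F_*$ preserves continuity and holomorphy. If $q>0$ has weight $-1$, then
\[
\|F_*q\|(z)=\sum_{F(x)=z}e^{\sigma(x)}\|q\|(x).
\]
Adding a constant to $\sigma$ thus rescales $F_*$. If $\sigma$ lifts a self-map $f$, we lift $f^m$ by $\sigma_m=\sum_{j<m}\sigma\circ f^j$, so that $(f^m)_*=(f_*)^m$.

The following examples prove the Corollary.

\medskip\noindent
{\bf 1. Untwisted domains.} Condition (H) holds with $\beta=0$ on $B$-regular domains \cite{Si}. These include the domains of finite type \cite{Ca} and the $LB$-regular domains of \cite{Op1}. It also holds when a defining function is psh on $b\om$ \cite{FH}, in particular on convex domains.

\medskip\noindent
{\bf 2. Multivalued defining functions.} Suppose that $e^B\rho$ is psh for one defining function $\rho$. Then $-(-e^B\rho)^\eta$ is psh for all $\eta\in(0,1)$, and (H) holds.

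\medskip\noindent
{\bf 3. Worm domains.} Let $\phi\geq0$ be smooth and convex on $\R$, with zero set a compact interval. In the coordinates $(w,z_1,\dots,z_{n-1})$ set
\[
\rho=\big|w-e^{i\log|z_1|^2}\big|^2-1+\phi(\log|z_1|^2)+\sum_{j\geq2}|z_j|^2 .
\]
Write $h=2\log z_1=x+iy$ and take $\beta=dy$. Then
\[
e^y\rho=|we^{-ih/2}|^2-2\re(we^{-ih})+e^y\phi(x)+\sum_{j\geq2}|z_je^{-ih/2}|^2
\]
is psh, because $\phi''+\phi\geq0$. This is the computation of \cite{DF2}. The index of $\{\rho<0\}$ tends to $0$ as the interval grows \cite{DF1}. For $n=2$ the Bergman projection does not preserve $\mathcal C^\infty(\overline\om)$ \cite{Ch}; see \cite{BSa} for irregularity in higher dimension.

\section{Preliminaries.}
\subsection{Two inequalities.}
At $x\in\om$ there is a disc of radius $c\delta(x)$ in every direction, and one of radius $c\delta(x)^{1/2}$ in every direction of $\ker\partial\delta$. By Cauchy's inequalities, a holomorphic map $F:\om\to\om'$ therefore satisfies
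\begin{equation}\label{cauchy}
|F'\xi|\leq C\big(\delta^{-1}|\partial\delta(\xi)|+\delta^{-1/2}|\xi|\big).
\end{equation}

Next, let $v>0$ be a continuous superharmonic function of weight $j\in[0,1]$ on $\om'$. Apply the minimum principle along a chain of boundedly many balls starting from $\B$, and then Hopf's lemma in an interior tangent ball of fixed radius. This gives
\begin{equation}\label{hopf}
\|v\|\geq c\,\delta'\min_\B\|v\|,
\end{equation}
with $c$ independent of $v$ and $j$.

\subsection{Iterates.}
\begin{lemma}\label{iter}
Let $f:\om\to\om$ be proper, of degree $d\geq2$.
\begin{enumerate}
\item[i)] Some iterate of $f$ acts trivially on $H^1(\om,\R)$.
\item[ii)] $J_m\to0$ locally uniformly.
\item[iii)] For every compact $K\subset\om$ there is $C$ such that $\delta\geq e^{-Cm}$ on $f^m(K)\cup f^{-m}(K)$ for all $m\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
i) For a loop $\gamma$, the lengths of the loops $f^m\circ\gamma$ are bounded by \eqref{cauchy}. Every cohomology class has a bounded representative. So the maps $f^m$ induce only finitely many endomorphisms of the lattice $H_1(\om,\mathbb Z)/\text{torsion}$. These are invertible over $\mathbb Q$, since a loop can be moved off the critical values and then has a multiple which lifts to a loop. Hence $f$ acts with finite order.

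ii) A limit of $(f^m)$ either takes its values in $b\om$ or factors through a holomorphic retraction, and the retract has dimension $n$ only when $f$ is an automorphism (\cite{Ab}, Theorems 2.1.29 and 2.4.3). So all limits have zero Jacobian.

iii) Let $v_m$ be either $\delta^a\circ f^m$ or, as in \cite{Ra}, the function $z\mapsto\min\{\delta^a(x):f^m(x)=z\}$. Both are positive, continuous and superharmonic. With $L=f(\B)\cup f^{-1}(\B)$, inequality \eqref{hopf} gives
\[
\min_\B v_{m+1}\geq\min_Lv_m\geq c\min_\B v_m .
\]
Iterate, and apply \eqref{hopf} once more to pass from $\B$ to $K$.
\end{proof}

\subsection{Strictly pseudoconvex points and tangent fields.}
The only extension theorem for maps that we need is Bell's \cite{Bl}: \emph{a proper holomorphic map between smoothly bounded pseudoconvex domains extends smoothly near each strictly pseudoconvex boundary point of the source.}

Let $F$ be a proper self-map of a domain satisfying (H). Near $S$ we can write $\delta\circ F=\alpha_F\,\delta$ with $\alpha_F$ smooth. Take $\eta=2/3$ in (H), compose with $F$ and apply Hopf's lemma near $y\in S$. We get $\delta\circ F\geq c\,\delta^{3/2}$ on the normal at $y$, whence $\alpha_F(y)>0$. Let $\lambda$ be the modulus of the determinant of the bordered complex Hessian of $\delta$, so that $S=\{\lambda>0\}\cap b\om$. The usual transformation rule reads
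\begin{equation}\label{levi}
\alpha_F^{\,n+1}\,\lambda=|J_F|^2\;\lambda\circ F\qquad\text{on }S .
\end{equation}
In particular $F(S)\subset S$ and $J_F\neq0$ on $S$, as in \cite{DF3}.

On a twisted domain, let $\g$ be the real vector space of \emph{meromorphic} vector fields $X$ of weight $-1$ which have no pole near $S$, extend smoothly to $S$, and satisfy $X\delta\in\R$ on $S$. Let $\h\subset\g$ consist of the holomorphic fields that are smooth on $\overline\om$ and satisfy $X\delta\in\R$ on all of $b\om$.

For $X\in\g$, the flow of $iX$ acts on $S$ by local CR automorphisms. The germ of this flow at one point determines $X$, by boundary uniqueness. The infinitesimal CR automorphisms of a smooth strictly pseudoconvex germ form a space of dimension at most $n^2+2n$ \cite{CM}. So $\g$ has finite dimension. This is false for $n=1$.

\begin{prop}\label{project}
Let $f$ be a proper self-map of degree $d$, with a lift, of a domain satisfying {\rm(H)}. For $X\in\h$ and $m\geq1$, the holomorphic field $f^m_*X$ belongs to $\g$ and
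\[
(f^m)'\,X=d^{-m}\,(f^m_*X)\circ f^m .
\]
\end{prop}
\begin{proof}
The map $F=f^m$ sends $S$ into $S$ and is a local diffeomorphism there, so $F^*\g\subset\g$. Since $F^*$ is injective and $\g$ has finite dimension, $F^*$ is onto. Hence $X=F^*X'$ with $X'\in\g$, and $F_*X=d^mX'$.
\end{proof}

\section{A model situation: circular domains.}
The contradiction that we aim at comes from the following estimate, which is proved in the next part.

\begin{prop}\label{count}
Let $f$ be a non-injective proper self-map of a domain satisfying {\rm(H)}. There are $C,c>0$ with the following property. For all $m\geq2$ and $t\in(0,c)$ there is a measurable set $\Sigma$ with $\vol\Sigma\leq Ce^{-cm^2}$ such that every fibre of $f^m$ has at most $(m/t)^C$ points in $\{\delta\geq t\}\setminus\Sigma$.
\end{prop}

To see how it is used, let $\om$ be a complete circular domain with smooth psh gauge. Take $\beta=0$, and suppose that $f$ has degree $d\geq2$.

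\medskip\noindent
{\bf Fact 1:} \emph{If $f^m(x)=f^m(y)$, then $f^m(x/2)=f^m(y/2)$.}

Indeed $X=-\sum z_j\partial/\partial z_j$ belongs to $\h$. By Proposition \ref{project}, the curves $f^m(e^{-s}x)$ and $f^m(e^{-s}y)$ solve the same Cauchy problem.

\medskip\noindent
{\bf Fact 2:} \emph{Fix a small $t$ with $\frac12\om\subset\{\delta\geq t\}$. For large $m$, some regular value $z\in\B$ of $f^m$ has no preimage in $2\Sigma$.}

Indeed $|J_m|\leq e^{Cm}$ on $f^{-m}(\B)$, by \eqref{cauchy} and Lemma \ref{iter}. So the values to be avoided fill a volume at most $Ce^{Cm-cm^2}$.

\medskip\noindent
{\bf Conclusion:} Halving the $d^m$ preimages of $z$ gives $d^m$ points of one fibre in $\{\delta\geq t\}\setminus\Sigma$. This is impossible for large $m$.

\medskip
In general no field is given. We shall have to produce one, and to show that it is transverse enough to the boundary at most points of a fibre.

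\section{Fibres of the iterates.}
In this part $f$ is as in Proposition \ref{count}.

\subsection{A lower bound for the Jacobian.}
We begin with an averaged form of Hopf's lemma, which uses only pseudoconvexity. Brackets denote means with respect to $\theta$.

\begin{lemma}\label{disc}
Let $\varphi$ be a holomorphic map from the unit disc to $\om$, smooth up to the circle. Suppose that $\delta\circ\varphi(e^{-t-i\theta})=t\,\nu(t,\theta)$, with $\nu$ smooth and positive up to $t=0$. Then
\[
\langle\log\nu(0,\cdot)\rangle\geq\langle\log\nu(1,\cdot)\rangle-C,
\]
where $C$ depends only on $\om$.
\end{lemma}
\begin{proof}
Near $b\om$ choose a smooth field $\xi$ with $\xi\delta=1$. The form $-H\delta$ is nonnegative on $\ker\partial\delta$. Evaluating it on $v-\partial\delta(v)\xi$ gives $-H\delta(v)\geq2\re\big(\partial\delta(v)\overline{\gamma(v)}\big)$ for a smooth $(1,0)$-form $\gamma$, which we extend to $\overline\om$. Hence $u=-\log\delta$ satisfies
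\[
Hu(v)\geq|\partial u(v)-\gamma(v)|^2-C|v|^2\qquad\text{on }\om .
\]
Regard $\varphi$ as a function of $w=t+i\theta$. Put
\[
U=\langle u\circ\varphi\rangle,\qquad b=2\re\langle\gamma(\varphi')\rangle,\qquad e=\langle|\varphi'|^2\rangle,\qquad g(t)=\int_t^\infty e .
\]
Then $U''\geq(U'-b)^2-Ce$. Since $|\partial_{\bar w}\gamma(\varphi')|\leq C|\varphi'|^2$ and $b(\infty)=0$, we have $|b|\leq Cg$. Since $\langle|\varphi|^2\rangle''=4e$ and $\varphi$ is bounded, $\int_0^\infty g=\int_0^\infty te\,dt\leq C$.

Let $V=U+\log t=-\langle\log\nu\rangle$. The inequality $x^2\geq-2x/t-1/t^2$ yields
\[
(t^2V')'=t^2U''+2tU'+1\geq-C(tg+t^2e).
\]
As $V$ is smooth at $0$, two integrations give $V(1)-V(0)\geq-C\int_0^1(g+te)\,dt\geq-C$.
\end{proof}

\begin{lemma}\label{jac}
There is a point $z_*\in\om$ such that $|J_m(z_*)|\geq e^{-Cm}$ for all $m\geq1$.
\end{lemma}
\begin{proof}
Let $y\in b\om$ be farthest from the origin, and let $\ell(z)=|y|^2-\sum z_j\overline{y_j}$. For small $s>0$, the cap $P=\overline\om\cap\{\re\ell\leq 2s\}$ meets $b\om$ only at strongly convex points. These lie in $S$, so the zeros of $J_m$ in $P$ form a compact subset of $\om$.

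No such zero has $\re\ell<2s$. Otherwise $\re\ell$ would attain a minimum on a component of $\{J_m=0\}$. It would be constant on this component, which would then be a compact analytic set of dimension $n-1\geq1$.

A complex line in $\{\ell=s\}$ through a point of $\om$ cuts out a smooth convex disc, transverse to $b\om$, with boundary in $S$. Let $\iota$ be a Riemann map of this disc, and $z_*=\iota(0)$. Apply Lemma \ref{disc} to $f^m\circ\iota$. With Lemma \ref{iter} iii), it shows that the mean of $\log\alpha_{f^m}\circ\iota$ on the unit circle is at least $-Cm$. By \eqref{levi}, $|J_m|^2\geq c\,\alpha_{f^m}^{\,n+1}$ on the boundary of the disc. We conclude because $\log|J_m\circ\iota|$ is harmonic.
\end{proof}

\subsection{Proof of Proposition \ref{count}.}
On $\{\delta>t/4\}$ the function $v=\log(Ct^{-n}/|J_m|)$ is positive and plurisuperharmonic. By Lemma \ref{jac}, $v(z_*)\leq Cm/t$. Cover $\{\delta\geq t\}$, with bounded overlap, by $O(t^{-2n})$ balls $B(x,c\delta(x))$ centred in this set, where $c$ is a small constant.

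Each of these balls is joined to $z_*$ by a chain of $O(\log1/t)$ balls of the same kind, each contained in a fixed multiple of the previous one. The mean of $v$ on a ball decreases when the ball is dilated. So the mean grows by at most a fixed factor at each step of the chain, and it is at most $mt^{-C_1}$ on each ball of the cover. By the exponential integrability of psh functions (\cite{Ho}, Theorem 4.4.5), the mean of $\exp(c\,t^{C_1}v/m)$ on each ball is bounded. Hence
\[
\Sigma=\{\delta\geq t,\ |J_m|<e^{-\Lambda}\},\qquad\Lambda=m^3t^{-C_1},
\]
has volume at most $Ce^{-cm^2}$.

Rescale one ball of the cover to the unit ball. Then $f^m$ becomes a map $G$ which is bounded by a constant on the ball of radius $4$. The points to be counted are solutions of an equation $G=z$ at which $|J_G|\geq e^{-2\Lambda}$. At such a solution $\zeta_0$ we have $\|G'(\zeta_0)^{-1}\|\leq Ce^{2\Lambda}$. By the inverse function theorem, $\zeta_0$ is the only solution within distance $\varrho=ce^{-2\Lambda}$. Moreover, every holomorphic map that is $c\varrho^2$-close to $G$ on the ball of radius $2$ has a nondegenerate solution within $\varrho/3$ of $\zeta_0$.

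This applies to the Taylor polynomial of $G$ of degree $C\Lambda$. By B\'ezout's theorem there are at most $(C\Lambda)^n$ such points in the ball. It remains to sum over the balls. \qed

\section{Direct images of the normal field.}
In this part $(\om,\beta)$ satisfies (H), $(\om',\beta')$ is any twisted domain, and the $F_k:\om\to\om'$ are proper maps with lifts $\sigma_k$. Set
\[
\m(F_k)=\max_{z\in\B}\sum_{F_k(x)=z}\frac{e^{\sigma_k(x)}}{\delta(x)} .
\]
We say that $(F_k)$ \emph{escapes} if, for all compact sets $K\subset\om$ and $K'\subset\om'$,
\begin{equation}\label{escape}
\int_{K\cap F_k^{-1}(K')}e^{\sigma_k}|J_{F_k}|^2\,dV=o\big(\m(F_k)\big).
\end{equation}

For $\eta\in[\frac12,1)$ let $r=-e^B\rho_\eta$, which has weight $1$, and let $W=1/r$. The \emph{normal field} is
\[
N=\vartheta\,\frac{\sum\overline{r_j}\,\partial/\partial z_j}{\sum|r_j|^2},\qquad r_j=\frac{\partial r}{\partial z_j},
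\]
where $\vartheta$ is a cut-off function equal to $1$ near $b\om$. It has weight $-1$, and $Nr=1$ near $b\om$.

Below, the constants $C,c$ depend neither on $k$ nor on $\eta$, while $C_\eta$ may depend on $\eta$. Taking $\vartheta$ supported in a thin enough collar, we have
\begin{equation}\label{N}
|N|\leq C\delta W,\qquad|\nabla N|\leq C_\eta\,\delta W .
\end{equation}
Put $\m_\eta(F_k)=\max_\B\|F_{k*}W\|$. It agrees with $\m(F_k)$ up to a factor $C_\eta$. Finally let
\[
M_{k,\eta}=\frac{F_{k*}W}{\m_\eta(F_k)},\qquad X_{k,\eta}=\frac{F_{k*}N}{\m_\eta(F_k)} .
\]
A \emph{limit field} is a field obtained from the $X_{k,\eta}$ by letting first $k\to\infty$ and then $\eta\to1$, along subsequences, in the weak-$*$ topology of $L^\infty_{\rm loc}$. Such limits exist by Lemma \ref{harnack} below.

\begin{prop}\label{field}
If $(F_k)$ escapes, every limit field $X$ belongs to $\h(\om')$ and satisfies $c\leq\max_\B\|X\|\leq C$.
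\end{prop}

In the proof we fix $\eta$, and we add a constant to $\sigma_k$ so that $\m_\eta(F_k)=1$. We write $F,M,X_k$ for $F_k,M_{k,\eta},X_{k,\eta}$, and $g_i$ for the local inverse branches of $F$. The symbol $o(1)$ refers to $k\to\infty$. Bounds on a compact set are understood in finitely many fixed primitives.

\subsection{A priori bounds.}
\begin{lemma}\label{harnack}
We have $|X_k|\leq CM$, $\|M\|\leq C\delta'^{-1/\eta}$ and $\int_{2\B}\|M\|\geq c$. On each compact $K'\subset\om'$,
\[
\int_{K'}\sum_i\Big(\Delta(W\circ g_i)+(W\circ g_i)\,|g_i'|^2\Big)\leq C(K').
\]
If $(F_k)$ escapes, then $F_*(\delta W)\to0$ in $L^1_{\rm loc}$.
\end{lemma}
\begin{proof}
By \eqref{cauchy} and \eqref{N}, $|F'N|\leq CW$. This is the first inequality.

The function $(t_i)\mapsto(\sum t_i^{-1/\eta})^{-\eta}$ is concave and increasing, and $r^\eta$ is plurisuperharmonic. So $M^{-\eta}$ is superharmonic off the critical values, hence everywhere by continuity. Now \eqref{hopf} gives the second inequality. The third holds because $M$ is subharmonic and $\max_\B\|M\|=1$.

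The subharmonic functions $M$ and $F_*(e^{|x|^2}W)$ are locally uniformly bounded, so their Laplacians have locally bounded mass. Moreover $H(e^{|x|^2}W)(v)\geq W|v|^2$, since $\log W$ is psh. This gives the integral bound.

For the last assertion, the branches with $\delta\circ g_i\leq s$ contribute at most $sM$. The others are handled by \eqref{escape}, after a change of variables.
\end{proof}

\subsection{Limit fields are holomorphic.}
\begin{lemma}\label{dbar}
If $(F_k)$ escapes, then $\int_{K'}|\bar\partial X_k|\leq C(K')\sqrt{1-\eta}+o(1)$.
\end{lemma}
\begin{proof}
Let $\eps=1-\eta$. Condition (H) says that the Hermitian form $L=-Hr+\eps W|\partial r|^2$ is nonnegative. Also
\[
HW=W^2L+(2-\eps)W^3|\partial r|^2 .
\]
In a thin collar, $Nr=1$ and $L(N)\leq(\eps+C_\eta\delta)W\leq2\eps W$. There the Cauchy--Schwarz inequality for $L$ gives
\[
W|Hr(N,v)|\leq W\sqrt{2\eps WL(v)}+\eps W^2|\partial r(v)|\leq3\sqrt{\eps\,W\,HW(v)} .
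\]
Let $N_v=\sum\overline{v_l}\,\partial N/\partial\bar z_l$. Differentiating $Nr=1$ gives $\partial r(N_v)=-Hr(N,v)$. The form $\partial\delta/\delta-\partial r/r$ is bounded by $C_\eta$. So \eqref{cauchy} and \eqref{N} yield
\[
|F'N_v|\leq C\sqrt{\eps\,W\,HW(v)}+C_\eta\,\delta^{1/2}W|v| .
\]
After increasing $C_\eta$, this holds outside the collar as well.

Off the critical values, $\partial X_k/\partial\bar z_l$ is the sum over $i$ of the vectors $F'N_v$, taken at $g_i$ with $v=\partial g_i/\partial z_l$. Hence
\[
|\bar\partial X_k|\leq C\sqrt\eps\,M^{1/2}\Big(\sum\Delta(W\circ g_i)\Big)^{1/2}+C_\eta\big(F_*(\delta W)\big)^{1/2}\Big(\sum (W\circ g_i)|g_i'|^2\Big)^{1/2}.
\]
The field $X_k$ is locally bounded and the critical values have real codimension two, so they do not contribute to the distribution $\bar\partial X_k$. We conclude by Lemma \ref{harnack}.
\end{proof}

Limit fields are therefore holomorphic, and they satisfy $\|X\|\leq C/\delta'$.

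\subsection{The flux through the boundary.}
We must still exclude cancellation in the sum $F_*N$, and obtain the boundary condition. One integration by parts gives both.

Fix a smooth positive function $\psi$ of weight $1$ on $\overline{\om'}$ with $H(\log\psi)(v)\geq|v|^2$, for instance $e^{B'+R|z|^2}$ with $R$ large. Constants may now depend on $\psi$, but not on the parameters $p$ and $t$ below.

\begin{lemma}\label{flux}
Suppose that $(F_k)$ escapes, that $0<p\leq a/2$ and that $1/\eta\leq1+p/2$. For large $k$ there are real numbers $E_k\in[c,C]$ such that, for all $t>0$,
\[
\Big|\int_{\delta'>t}\psi\,X_k(\delta'^{\,p})\,dV-E_k\Big|\leq C\big(\sqrt p+t^{p/4}\big)+o(1).
\]
\end{lemma}
\begin{proof}
We work on $\om$. Put
\[
Q=|J_F|^2\,\psi\circ F,\qquad u=-\log\delta'\circ F,\qquad\chi=e^{-pu},\qquad d\mu=\chi\,Q\,W\,dV .
\]
The measure $\mu$ has weight $0$, and its image under $F$ is $\delta'^{\,p}\psi M\,dV$. By Lemma \ref{harnack},
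\begin{equation}\label{mu}
\mu(\om)\leq C/p,\qquad\mu\{\delta'\circ F\leq t\}\leq Ct^{p/2}/p,\qquad\int\delta\,d\mu=o(1).
\end{equation}
Let $A=\delta|\nabla u|$ and $D=\delta(\Delta Q/Q)^{1/2}$. Since $\log Q$ is psh, $\delta|\nabla Q|\leq DQ$.

\medskip\noindent\underline{Step 1: an energy bound.} We claim that, for large $k$,
\begin{equation}\label{energy}
\int(D^2+pA^2)\,d\mu\leq C .
\end{equation}
From $\Delta u\geq a|\nabla u|^2$ we get $\Delta\chi\leq-\frac{ap}2\chi|\nabla u|^2$. The function $\delta W$ is smooth and positive on $\overline\om$. So $\omega=\delta^2W$ satisfies
\[
|\nabla\omega|\leq(C+C_\eta\delta)\,\delta W,\qquad|\Delta\omega|\leq C_\eta\,\delta W .
\]
Let $\zeta=\zeta_0(\delta/s)$ be a cut-off function, equal to $0$ for $\delta\leq s$ and to $1$ for $\delta\geq2s$. Green's formula gives
\begin{align*}
\int\zeta^2D^2d\mu=\int Q\,\Delta(\zeta^2\chi\omega)\,dV
&\leq\int\zeta^2\Big(-\frac{ap}2A^2+pA(C+C_\eta\delta)+C_\eta\delta\Big)d\mu\\
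&\qquad+C_\eta\int_{\delta\leq2s}(\zeta A+1)\,d\mu .
\end{align*}
Absorbing the terms that are linear in $A$, we find
\[
\int\zeta^2\Big(D^2+\frac{ap}4A^2\Big)d\mu\leq Cp\,\mu(\om)+C_\eta\int\delta\,d\mu+\frac{C_\eta}p\,\mu\{\delta\leq2s\}.
\]
Let $s\to0$ and use \eqref{mu}.

\medskip\noindent\underline{Step 2: the flux is almost real.} Define the real number
\[
E_k=\int\chi\,r\,HQ(N)\,dV .
\]
By \eqref{N} and \eqref{energy}, $0\leq E_k\leq C\int D^2d\mu\leq C$. Move the antiholomorphic derivative from $Q$ onto $\chi\, r\,N_j\overline{N_l}$. Using \eqref{N} and $|\overline Nr-1|\leq C_\eta\delta$, we get
\[
\Big|E_k+\int\chi\,NQ\,dV\Big|\leq Cp\int AD\,d\mu+C_\eta\int\delta D\,d\mu\leq C\sqrt p+o(1).
\]
A second integration by parts gives
\[
\Big|\int\chi\,NQ\,dV+\int Q\,N\chi\,dV\Big|\leq C_\eta\int\delta\,d\mu=o(1).
\]
There are no boundary terms: inserting $\zeta$ creates errors bounded by $C\int_{\delta\leq2s}(1+D)\,d\mu$, which tends to $0$ with $s$.

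By \eqref{mu} and \eqref{energy}, the region $\{\delta'\circ F\leq t\}$ contributes to $\int Q\,N\chi\,dV$ at most
\[
Cp\int_{\delta'\circ F\leq t}A\,d\mu\leq Ct^{p/4}.
\]
The rest equals $\int_{\delta'>t}\psi\,X_k(\delta'^{\,p})\,dV$, by a change of variables.

\medskip\noindent\underline{Step 3: the flux is positive.} Let $Y=rF'N$. Since $HQ(v)\geq Q|F'v|^2$,
\[
E_k\geq\int|Y|^2d\mu\geq c\int_{2\B}F_*(W|Y|^2).
\]
On a branch which lies where $Nr=1$, the form $\partial\log(r\circ g_i)$ takes the value $1$ on $Y\circ g_i$. For such a branch, the formula for $HW$ gives
\[
W\circ g_i\leq C\big((W|Y|^2)\circ g_i\big)^{1/2}\big(\Delta(W\circ g_i)\big)^{1/2}.
\]
On the other branches $W\leq C_\eta\delta W$. Sum over $i$ and integrate over $2\B$. Lemma \ref{harnack} yields $c\leq CE_k^{1/2}+o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{field}.}
Let $X$ be a limit field. It is holomorphic with polynomial growth. So $X\delta'$ has a boundary value $\Theta$ in the sense of distributions (\cite{BER}, Chapter VII), which we normalize by
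\[
\langle\Theta,\psi\rangle=\lim_{t\to0}\int_{\delta'=t}\psi\,X\delta'\,\frac{dS}{|\nabla\delta'|}.
\]
By the coarea formula,
\[
\langle\Theta,\psi\rangle=\lim_{p\to0}\ \lim_{t\to0}\int_{\delta'>t}\psi\,X(\delta'^{\,p})\,dV .
\]
In Lemma \ref{flux} let successively $k\to\infty$, $\eta\to1$, $t\to0$ and $p\to0$. We find that $\langle\Theta,\psi\rangle$ is real and at least $c$.

The admissible functions $\psi$ contain a $\mathcal C^2$-open set, so they span all smooth real functions of weight $1$. Thus $\Theta$ is real, and $X\in\h(\om')$ by Proposition \ref{smooth}. For one fixed $\psi$, the map $X\mapsto\langle\Theta,\psi\rangle$ is a linear form on the finite dimensional space $\h(\om')$. Its lower bound gives $\max_\B\|X\|\geq c$. \qed

\section{Compactness and injectivity.}
\subsection{Proof of Theorem \ref{compact}.}
Take all twists and lifts equal to zero. A sequence with $\m(F_k)\to\infty$ escapes, because the Jacobians are locally bounded. Proposition \ref{field} then gives a nonzero $X\in\h(\om')$. The flow of $iX$ is a one-parameter group of automorphisms of $\om'$, contrary to the hypothesis.

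So $\m(F)$ is bounded over all proper maps $F$, and $\deg F\leq\m(F)\max\delta$ is bounded too. Lemma \ref{harnack} with $\eta=\frac12$ gives $\delta'\circ F\leq C\delta^{1/2}$ uniformly in $F$. In particular the sets $F^{-1}(\B)$ stay in a compact set, so every limit map takes some value in $\B$. By the maximum principle for $-\delta'^{\,a}$, it maps $\om$ into $\om'$. It satisfies the same uniform inequality, hence it is proper. \qed

\subsection{Proof of Theorem \ref{main}.}
Suppose that $f$ has degree $d\geq2$. By Lemma \ref{iter} i), we may replace $f$ by an iterate and assume that it has a lift. Write $\m_m=\m(f^m)$. By Lemma \ref{harnack}, $e^{\sigma_m}\leq C(K')\,\m_m$ on $f^{-m}(K')$. Since $J_m\to0$, the sequence $(f^m)$ escapes.

\medskip\noindent\underline{Step 1: a field of maximal growth.} \emph{There is $X\in\h$ such that, for every $\eps>0$,
\begin{equation}\label{growth}
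\max_\B\|f^m_*X\|\geq e^{-\eps m}\,\m_m\qquad\text{for infinitely many }m .
\end{equation}}
Let $\kappa$ be the largest of the numbers $\limsup(\max_\B\|f_*^mX\|)^{1/m}$, as $X$ runs through a basis of $\h$. It is finite and positive, because $\h\neq0$ and $f_*=d\,(f^*)^{-1}$ is invertible on $\g$. It suffices to prove that $\limsup\m_m^{1/m}\leq\kappa$.

Otherwise choose $\kappa'$ strictly between these two numbers. For fixed $j$ and $\eta$, there are infinitely many $m$ with $\m_\eta(f^{m+j})\geq\kappa'^{\,j}\m_\eta(f^m)$. For these $m$,
\[
X_{m+j,\eta}=\theta\,f^j_*X_{m,\eta},\qquad0<\theta\leq\kappa'^{\,-j}.
\]
The operator $f^j_*$ is weak-$*$ continuous. Passing to the limit, we get two limit fields with $X'=\theta f_*^jX$ and $0\leq\theta\leq\kappa'^{\,-j}$. For large $j$ this contradicts the bounds of Proposition \ref{field}.

\medskip
Fix such an $X$, a number $\eps\in(0,1)$, and a large $m$ satisfying \eqref{growth}. Put
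\[
F=f^m,\qquad\tau=e^{-2\eps m},\qquad\widehat X=e^BX_B .
\]
Here $\widehat X$ is an ordinary smooth field on $\overline\om$, and we extend it to a neighbourhood. The constants below do not depend on $m$ or $\eps$. The fields $f^m_*X$ lie in a finite dimensional space of holomorphic fields. Hence $\|F_*X\|\geq\frac12e^{-\eps m}\m_m$ on a ball $\B_m\subset\B$ whose radius is independent of $m$.

\medskip\noindent\underline{Step 2: transversality on half of a fibre.} Let $z\in\B_m$ be a regular value of $F$. Call $x\in F^{-1}(z)$ \emph{good} if
\[
e^{\sigma_m(x)}/\delta(x)\leq2d^{-m}\m_m .
\]
By the definition of $\m_m$, at least $d^m/2$ points of the fibre are good. At every point of the fibre, Proposition \ref{project} and \eqref{cauchy} give
\begin{equation}\label{trans}
\tfrac12\,d^{-m}e^{-\eps m}\m_m\leq e^{\sigma_m}|F'\widehat X|\leq C\,\frac{e^{\sigma_m}}\delta\big(|\widehat X\delta|+\delta^{1/2}\big).
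\end{equation}
So $|\widehat X\delta|+\delta^{1/2}\geq c\sqrt\tau$ at good points. Since $\im\widehat X\delta=O(\delta)$ and $m$ is large, each good point satisfies
\[
\delta\geq\tau^2\qquad\text{or}\qquad|\re\widehat X\delta|\geq\tau .
\]

Let $\Phi_s(x)$ be the position at time $s$ of the trajectory from $x$ of the branch $X_B$ with $B(x)=0$. It is smooth in $(s,x)$, and $\Phi_s$ is a diffeomorphism close to the identity for small $s$. Let $x$ be good. By the alternative above, for one choice of sign and all $s$ of that sign with $\tau^3\leq|s|\leq2\tau^3$,
\begin{equation}\label{rise}
\text{the trajectory stays in $\om$ up to time $s$, and }\ \delta(\Phi_s(x))\geq\tau^4 .
\end{equation}

\medskip\noindent\underline{Step 3: counting.} Let $\Sigma$ be given by Proposition \ref{count} for $t=\tau^4$. Fix a primitive $B'$ on $\B$. Near $x\in F^{-1}(z)$ it determines the branch of $X$ with $B=B'\circ F-\sigma_m$. Following this branch during a time $T$ leads to $\Phi_s(x)$, where
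\[
s=s(x,T)=T\,e^{\sigma_m(x)-B'(z)} .
\]
Let $\mathcal N(z,T)$ be the number of points $x\in F^{-1}(z)$ for which $\tau^3\leq|s|\leq2\tau^3$, property \eqref{rise} holds, and $\Phi_s(x)\notin\Sigma$.

By Proposition \ref{project}, $F$ maps all these trajectories onto a single one, the trajectory of $d^{-m}(F_*X)_{B'}$ starting at $z$. So their endpoints lie in one fibre of $F$. The endpoints are also distinct. Indeed, the branch of $X$ at an endpoint is determined by the branch of $B'$ at its image, so two trajectories with a common endpoint solve the same backward Cauchy problem. Proposition \ref{count} now gives
\begin{equation}\label{upper}
\mathcal N(z,T)\leq(m\,e^{8\eps m})^C .
\end{equation}

We bound $\mathcal N$ from below on average. By \eqref{trans} and Lemma \ref{iter} iii), good points satisfy
\[
e^{-Cm}\leq e^{\sigma_m}\,d^m/\m_m\leq C .
\]
Hence there is a set $I\subset\R\setminus\{0\}$ with $\int_IdT/|T|\leq Cm$ which contains every $T$ such that $\tau^3\leq|s(x,T)|\leq2\tau^3$ for some good point $x$ over $\B_m$. For fixed $x$ we have $dT/|T|=ds/|s|$. Therefore
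\[
\int_{\B_m}\!\int_I\mathcal N\,\frac{dT}{|T|}\,dV\geq\frac{\log2}2\,d^m\vol\B_m-\int_{F^{-1}(\B)}|J_m|^2\int_{\tau^3\leq|s|\leq2\tau^3}\mathbf 1_\Sigma\circ\Phi_s\,\frac{ds}{|s|}\,dV .
\]
Since $|J_m|\leq e^{Cm}$ on $F^{-1}(\B)$, the last term is at most $Ce^{Cm}\vol\Sigma$, which tends to $0$. Comparing with \eqref{upper}, we get
\[
d^m\leq Cm\,(m\,e^{8\eps m})^C
\]
for infinitely many $m$. Thus $d\leq e^{8C\eps}$ for every $\eps\in(0,1)$, which is absurd. \qed

\appendix
\section{Smoothness of tangent holomorphic fields.}
Pseudoconvexity plays no role in this appendix.

\begin{prop}\label{smooth}
Let $X$ be a holomorphic field of weight $-1$ on a twisted domain $\om$, with $\|X\|\leq C\delta^{-C}$. If the boundary distribution of $X\delta$ is real, then $X$ is smooth on $\overline\om$.
\end{prop}

The normal component of $X$ is smooth by reflection. The high derivatives of $X$ are then almost complex tangential, and we apply the maximum principle along their complex trajectories.

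\medskip\noindent{\bf Fact.} \emph{Near each point of $b\om$ there are smooth functions $a_j$, equal to $\partial\delta/\partial z_j$ on $b\om$, such that $G=\sum a_jX_j$ is smooth up to the boundary.}

\begin{proof}[Proof of the Proposition from the Fact]
Let $s(k)$ be the infimum of the numbers $s\geq0$ for which $\delta^s\|\nabla^kX\|$ is bounded. It is finite. If the sequence $s(k)$ is bounded, integration along normals shows that $X$ is smooth. So suppose that $s=s(k)>3$ for some $k\geq2$. For $R$ large and $t>0$, consider
\[
P_t=e^{R|z|^2}\,\frac{\delta^{s+1/2}}{\delta+t}\,\|\nabla^kX\| .
\]
This function tends to $0$ at $b\om$, so it has a maximum at some point $x$. As $t\to0$, the maximum tends to infinity and $\delta_0=\delta(x)$ tends to $0$. We use the branch with $B(x)=0$ and put $K=|\nabla^kX(x)|$. Then $K\delta_0^2\to\infty$. In what follows, constants are independent of $R$, and $t$ is small in terms of $R$.

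By maximality, $|\nabla^kX|\leq CK(\delta_0/\delta)^{5/2}$ where $|z-x|\leq2/R$ and $\delta\geq\delta_0/2$. Integrate this along inward segments of length $1/R$, at whose far ends the derivatives of $X$ are bounded in terms of $R$ only. On
\[
U=\{|z-x|<1/R,\ |\delta-\delta_0|<\delta_0/2\}
\]
we obtain
\[
|\nabla^kX|\leq CK,\qquad|\nabla^{k-1}X|\leq CK\delta_0,\qquad|\nabla^lX|\leq CK\delta_0^2\quad(l\leq k-2).
\]

Choose a holomorphic partial derivative $Z$ of order $k$ of $X$ with $|Z(x)|\geq cK$. Apply the same derivative to $G$, and recall that $\partial\delta/\partial z_j-a_j$ is a smooth multiple of $\delta$. This gives, on $U$,
\[
Z\delta=\delta\,\ell_z(Z)+\ell'_z(\nabla^{k-1}X)+O(K\delta_0^2),
\]
where $\ell_z$ and $\ell_z'$ are complex linear forms that depend smoothly on $z$. We freeze their coefficients at $x$. Take a bounded constant vector $\xi$ with $\xi\delta(x)=1$, and set
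\[
\widetilde Z=Z-\big(\delta_0\,\ell_x(Z)+\ell'_x(\nabla^{k-1}X)\big)\,\xi .
\]
This field is holomorphic on $U$. It satisfies $|\widetilde Z|\leq CK$, $|\widetilde Z(x)|\geq cK$ and
\[
|\widetilde Z\delta|\leq CK\big(|\delta-\delta_0|+\delta_0|z-x|+\delta_0^2\big).
\]

Solve $\varphi'=\widetilde Z(\varphi)/K$, $\varphi(0)=x$, in complex time $\zeta$, and let $\varrho=c/R$ with $c$ small. As long as $\varphi$ stays in $U$ and $|\zeta|\leq\varrho$, Gronwall's lemma along radii gives
\[
|\varphi-x|\leq C\varrho,\qquad|\delta\circ\varphi-\delta_0|\leq C\delta_0(\varrho^2+\delta_0).
\]
So $\varphi$ exists and stays in $U$ on the whole disc $|\zeta|\leq\varrho$.

Now compare the mean of $\log P_t\circ\varphi$ on the circle $|\zeta|=\varrho$ with its value at the centre.
\begin{itemize}
\item The term $\log|\nabla^kX|$ is subharmonic, so it does not decrease.
\item The term $B$ and the terms in $\delta$ lose at most $C(\varrho^2+\delta_0)$.
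\item The term $R|z|^2$ gains at least $R|\varphi'(0)|^2\varrho^2\geq cR\varrho^2$.
\end{itemize}
For $R$ large, and then $t$ small, the mean exceeds $\log P_t(x)$. This contradicts the choice of $x$.
\end{proof}

\begin{proof}[Proof of the Fact]
Choose linear coordinates $(z',w)$ in which $\om$ is locally $\{\im w>h(z',\re w)\}$. By Borel's lemma, every smooth function on $b\om$ has a smooth extension whose derivative $\partial/\partial\bar w$ vanishes to infinite order on $b\om$. Let $a_j$ and $\zeta$ be such extensions of $\partial\delta/\partial z_j$ and $\re w$.

Then $(z',\zeta)$ are smooth coordinates, in which $\om=\{\im\zeta>0\}$. Since $X$ has polynomial growth, $\partial G/\partial\bar\zeta$ extends smoothly by zero. The boundary value of $G$ is that of $X\delta$, hence it is real. So the reflection $G(z',\zeta)=\overline{G(z',\bar\zeta)}$ creates no jump. It defines, on a full neighbourhood, a distribution for which $\partial G/\partial\bar\zeta$ is smooth.

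After subtracting a smooth solution of the same equation, we may assume that $G$ is holomorphic in $\zeta$. It is still smooth for $\im\zeta\neq0$. Multiply $G$ by a cut-off function of $z'$ and take the Fourier transform in $z'$. The result is holomorphic in $\zeta$. It grows at most polynomially in the frequency, locally uniformly in $\zeta$, and it decreases rapidly for $\zeta$ in a small disc of the upper half-plane. By the two constants theorem it decreases rapidly, locally uniformly in $\zeta$. Hence $G$ is smooth.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ab} M. Abate, \emph{Iteration theory of holomorphic maps on taut manifolds}, Mediterranean Press, 1989.
\bibitem{Al} H. Alexander, Proper holomorphic mappings in $\C^n$, \emph{Indiana Univ. Math. J.} 26 (1977).
\bibitem{BER} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton Univ. Press, 1999.
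\bibitem{Ba} D. Barrett, Behavior of the Bergman projection on the Diederich--Forn\ae ss worm, \emph{Acta Math.} 168 (1992).
\bibitem{BSa} D. Barrett, S. \c Sahuto\u glu, Irregularity of the Bergman projection on worm domains in $\C^n$, \emph{Michigan Math. J.} 61 (2012).
\bibitem{BB} E. Bedford, S. Bell, Proper self-maps of weakly pseudoconvex domains, \emph{Math. Ann.} 261 (1982).
\bibitem{BP} E. Bedford, S. Pinchuk, Domains in $\C^{n+1}$ with noncompact automorphism group, \emph{J. Geom. Anal.} 1 (1991).
\bibitem{Bl} S. Bell, Local boundary behavior of proper holomorphic mappings, \emph{Proc. Sympos. Pure Math.} 41 (1984).
\bibitem{BC} S. Bell, D. Catlin, Boundary regularity of proper holomorphic mappings, \emph{Duke Math. J.} 49 (1982).
\bibitem{Be} F. Berteloot, Holomorphic vector fields and proper holomorphic self-maps of Reinhardt domains, \emph{Ark. Mat.} 36 (1998).
\bibitem{BS} H. Boas, E. Straube, De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\bar\partial$-Neumann problem, \emph{J. Geom. Anal.} 3 (1993).
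\bibitem{Ca} D. Catlin, Global regularity of the $\bar\partial$-Neumann problem, \emph{Proc. Sympos. Pure Math.} 41 (1984).
\bibitem{CM} S. S. Chern, J. Moser, Real hypersurfaces in complex manifolds, \emph{Acta Math.} 133 (1974).
\bibitem{Ch} M. Christ, Global $C^\infty$ irregularity of the $\bar\partial$-Neumann problem for worm domains, \emph{J. Amer. Math. Soc.} 9 (1996).
\bibitem{CPS} B. Coupet, Y. Pan, A. Sukhov, Proper holomorphic self-maps of quasi-circular domains in $\C^2$, \emph{Nagoya Math. J.} 164 (2001).
\bibitem{DF1} K. Diederich, J. E. Forn\ae ss, Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions, \emph{Invent. Math.} 39 (1977).
\bibitem{DF2} K. Diederich, J. E. Forn\ae ss, Pseudoconvex domains: an example with nontrivial Nebenh\"ulle, \emph{Math. Ann.} 225 (1977).
\bibitem{DF3} K. Diederich, J. E. Forn\ae ss, Proper holomorphic images of strictly pseudoconvex domains, \emph{Math. Ann.} 259 (1982).
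\bibitem{Ed} A. Edigarian, On the extension of proper holomorphic mappings between domains with real-analytic boundaries, arXiv:2612.38749.
\bibitem{FH} J. E. Forn\ae ss, A.-K. Herbig, A note on plurisubharmonic defining functions in $\C^n$, \emph{Math. Ann.} 342 (2008).
\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
\bibitem{Ja} J. Janardhanan, Proper holomorphic mappings of balanced domains in $\C^n$, arXiv:1404.4716.
\bibitem{Op1} E. Opshtein, Dynamique des applications holomorphes propres de domaines r\'eguliers et probl\`eme de l'injectivit\'e, arXiv:math/0501293.
\bibitem{Op2} E. Opshtein, A Wong--Rosay type theorem for proper holomorphic self-maps, arXiv:0809.3335.
\bibitem{Pa} S. J. Patterson, The limit set of a Fuchsian group, \emph{Acta Math.} 136 (1976).
\bibitem{Pi1} S. Pinchuk, Proper holomorphic maps of strictly pseudoconvex domains, \emph{Siberian Math. J.} 15 (1974).
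\bibitem{Pi2} S. Pinchuk, Holomorphic inequivalence of some classes of domains in $\C^n$, \emph{Math. USSR-Sb.} 39 (1981).
\bibitem{PSS} S. Pinchuk, R. Shafikov, A. Sukhov, Some aspects of holomorphic mappings: a survey, \emph{Proc. Steklov Inst. Math.} 298 (2017).
\bibitem{Ra} R. M. Range, The Carath\'eodory metric and holomorphic maps on a class of weakly pseudoconvex domains, \emph{Pacific J. Math.} 78 (1978).
\bibitem{Si} N. Sibony, Une classe de domaines pseudoconvexes, \emph{Duke Math. J.} 55 (1987).
\end{thebibliography}

\end{document}
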